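\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The Furstenberg set problem in $\mathbb{C}^{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

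\begin{document}

\begin{abstract}
We find the least possible Hausdorff dimension of an $(s,t)$-Furstenberg set in $\CC^{2}$, for all $s \in (0,2]$ and $t \in (0,4]$. It equals
\[ \min\left\{s+t,\tfrac{3s+t}{2},s+2\right\}, \]
except when $s \leq 1$ and $|t-2| < s$. In that range the subfield $\R$ gives smaller examples, and the answer is $s+\max\{1,t-1\}$. We also obtain the sharp exceptional set estimate for complex linear projections, and the sharp threshold in the complex $ABC$ sum-product problem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Three questions in fractal geometry, recently answered over the real numbers, are answered here over the complex numbers:
\begin{itemize}
\item How small can a Furstenberg set be?
\item How many linear projections of a given set can be small?
\item When must one of the sets $A+cB$, $c \in C$, be larger than $A$?
\end{itemize}
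In each case the complex answer has a regime with no real counterpart. All dimensions below are real Hausdorff dimensions, so $\Hd \CC = 2$.

\subsection{The real Furstenberg set theorem}

A set $F \subset \R^{2}$ is an \emph{$(s,t)$-Furstenberg set} if the lines $\ell$ with $\Hd(F \cap \ell) \geq s$ form a family of dimension at least $t$. The problem of bounding $\Hd F$ from below was popularised by Wolff \cite{Wo}. It is the continuum version of the Szemer\'edi--Trotter theorem.

\begin{thm}[Ren--Wang \cite{RW}]\label{thm:real}
Let $s \in (0,1]$ and $t \in (0,2]$. Every $(s,t)$-Furstenberg set $F \subset \R^{2}$ satisfies $\Hd F \geq \min\{s+t,(3s+t)/2,s+1\}$.
\end{thm}

The proof builds on the work of Orponen and Shmerkin \cite{OS}, who treated regular line families by reducing to an asymmetric sum-product estimate, the $ABC$ theorem. Their proof of that estimate goes back, through \cite{OSW} and \cite{OS23}, to Bourgain's discretised sum-product and projection theorems \cite{Bo1,Bo2}. These say in quantitative form that $\R$ has no Borel subrings of intermediate dimension.

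\subsection{Complex Furstenberg sets}

We call $F \subset \CC^{2}$ a \emph{complex $(s,t)$-Furstenberg set} if the complex affine lines $\ell$ with $\Hd(F \cap \ell) \geq s$ form a family of dimension at least $t$. The dimension of a family of lines is computed in the chart $(\theta,z) \mapsto \{y = \theta x+z\}$ and in the chart with $x$ and $y$ exchanged.

For finite configurations, the Szemer\'edi--Trotter bound holds in $\CC^{2}$ exactly as in $\R^{2}$, by theorems of T\'oth \cite{To} and Zahl \cite{Za}. This suggests the bound $\min\{s+t,(3s+t)/2,s+2\}$. However, $\CC$ does have a subring of intermediate dimension. The set $\R^{2}$ is a complex $(1,2)$-Furstenberg set, and its dimension is $2$ rather than $5/2$.

Complex versions of Bourgain's theorems have been proved by Bourgain and Gamburd \cite{BG} and by O'Regan \cite{OR}; see also He's projection theorem \cite{He}. They gain a small $\e$ over the trivial bounds. To our knowledge, no complex counterpart of the sharp Theorem \ref{thm:real} was known. To state ours, define for $s \in (0,2]$ and $t \in (0,4]$
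\[
\uu(s,t) := \begin{cases} \min\left\{t,\frac{s+t}{2},2\right\}, & s > 1, \\[2pt] \min\left\{t,\frac{s+t}{2},2,\max\{1,t-1\}\right\}, & s \leq 1. \end{cases}
\]

\begin{thm}\label{thm:main}
Let $s \in (0,2]$ and $t \in (0,4]$. Every complex $(s,t)$-Furstenberg set $F \subset \CC^{2}$ satisfies
\[ \Hd F \geq s+\uu(s,t), \]
and equality is attained for every pair $(s,t)$.
\end{thm}

Thus the Szemer\'edi--Trotter prediction fails precisely in the triangle $\{s \leq 1,\ |t-2| < s\}$. Unlike in the real case, the answer is discontinuous: for $t = 2$, it jumps from $2$ to $5/2$ as $s$ passes $1$.

\begin{remark}
A real Furstenberg set is also a complex one, so Theorem \ref{thm:main} contains Theorem \ref{thm:real}. We do not use Theorem \ref{thm:real} in the proof.
\end{remark}

The main work is in the following $\delta$-discretised statement. We write $|E|_{\delta}$ for the number of dyadic $\delta$-cubes meeting $E$. A \emph{$(\delta,s,C)$-set} is a non-empty, finite, $\delta$-separated set $E$ with $|E \cap B(x,r)| \leq Cr^{s}|E|$ for all $x$ and all $r \geq \delta$.

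\begin{thm}\label{thm:discrete}
Let $s \in (0,2]$, $t \in (0,4]$ and $u < \uu(s,t)$. There exist $\e,\delta_{0} > 0$ with the following property. Let $\delta \leq \delta_{0}$ be dyadic, and let $P \subset B(0,\delta^{-\e}) \subset \CC^{2}$ be a $(\delta,t,\delta^{-\e})$-set. For each $p \in P$, let $\Theta(p) \subset B(0,\delta^{-\e}) \subset \CC$ be a $(\delta,s,\delta^{-\e})$-set with at least $M$ elements. Then
\[ \big|\{(\theta,y-\theta x) : p = (x,y) \in P,\ \theta \in \Theta(p)\}\big|_{\delta} \geq M\delta^{-u}. \]
\end{thm}

\subsection{Complex projections and the $ABC$ problem}

For $\theta \in \CC$, let $\pi_{\theta}(x,y) := y-\theta x$.

\begin{thm}\label{thm:proj}
Let $K \subset \CC^{2}$ be a Borel set with $\Hd K = t > 0$, and let $E \subset \CC$ have $\Hd E = s > 0$. Then $\sup_{\theta \in E} \Hd \pi_{\theta}(K) \geq \uu(s,t)$. Consequently, for $0 < v \leq \min\{t,2\}$,
\begin{equation}\label{eq:exc}
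\Hd\{\theta : \Hd \pi_{\theta}(K) < v\} \leq \begin{cases} \max\{2v-t,0\}, & v \leq \max\{1,t-1\}, \\ \max\{2v-t,1\}, & v > \max\{1,t-1\}. \end{cases}
\end{equation}
The right-hand side cannot be lowered for any $t$ and $v$.
\end{thm}

The function behind all of these formulae is
\begin{equation}\label{eq:Phi}
\Phi(\alpha,\beta) := \begin{cases} \min\{\alpha+\beta,1\}, & \max\{\alpha,\beta\} \leq 1, \\ \min\{\alpha+\beta,2\}, & \max\{\alpha,\beta\} > 1, \end{cases} \qquad \alpha,\beta > 0.
\end{equation}
We set $\Phi(\alpha,\beta) := 0$ if $\alpha\beta = 0$. This function is the threshold in the complex $ABC$ problem.

\begin{cor}\label{cor:ABC}
Let $A,B,C \subset \CC$ be non-empty Borel sets with $\Hd A < \Phi(\Hd B,\Hd C)$. Then $\Hd(A+cB) > \Hd A$ for some $c \in C$. The conclusion can fail when $\Hd A = \Phi(\Hd B,\Hd C)$.
\end{cor}

\subsection{Structure of the paper}

Section \ref{s:prelim} sets up a notion of dimension for random points and lines, and proves a version of Mann's theorem on sumsets. In Section \ref{s:reduction} we reduce general point-line configurations to those with product structure. This reduction is used twice, at the arrows marked with a star:
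\begin{align*}
\text{Weak $ABC$ (Proposition \ref{prop:weak})} &\overset{\ast}{\Longrightarrow} \text{Strict Kaufman bound (Proposition \ref{prop:kaufman})} \\
&\Longrightarrow \text{Radial projections (Proposition \ref{prop:radial})} \\
&\Longrightarrow \text{Sharp $ABC$ (Theorem \ref{thm:ABC})} \\
&\overset{\ast}{\Longrightarrow} \text{Furstenberg sets (Theorem \ref{thm:discrete})}.
\end{align*}
The last implication is proved in Section \ref{s:furst}, and everything before it in Section \ref{s:ABC}. Section \ref{s:cont} contains the passage to Hausdorff dimension, and the examples.

\subsection{Some proof ideas}

\subsubsection{Product structure}
We start from the main idea of \cite{OS}: a suitably magnified piece of a configuration looks like a Cartesian product, and products are governed by an $ABC$ theorem with a sharp threshold. We also follow \cite{OS} in deducing this $ABC$ theorem from a radial projection theorem, the Pl\"unnecke inequality and a bound of Kaufman type \cite{Ka}.

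The radial projection theorem comes from the bootstrapping argument of Orponen, Shmerkin and Wang \cite{OSW}. Over $\CC$, the bootstrap can get stuck at dimension $1$, and this explains the two cases in \eqref{eq:Phi}.

\subsubsection{Adding scales}
Ren and Wang pass from regular to general sets with the high-low method. In $\CC^{2}$ that method detects when a projection fills up $\CC$, whereas we must also detect when it fills up a real line. We therefore argue differently.

We magnify the points on a line by $\delta^{-a}$, and the lines through a point by $\delta^{-b}$. For almost every $(a,b)$ the result is a product, with no regularity assumption. Let $\alpha(a)$ and $\beta(b)$ be the local dimensions of the points and of the lines at these scales. The $ABC$ theorem then gives a gain of $\Phi(\alpha(a),\beta(b))$ at scale $\delta^{a+b}$. A telescoping identity shows that gains at different values of $a+b$ add up, even if they come from unrelated pairs $(a,b)$. The total gain is therefore at least
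\[ \int_{0}^{1} \operatorname*{ess\,sup}_{a+b=c} \Phi(\alpha(a),\beta(b)) \, dc. \]

A Frostman condition reads $\int_{0}^{x}\alpha \geq \sigma x$ for all $x$, which is a lower bound on Schnirelmann density. Moreover, $\Phi$ describes the size of sums of initial segments in the group $(\R/\Z) \times (\Z/2\Z)$. The integral can thus be estimated by Dyson's proof \cite{Dy} of Mann's theorem \cite{Ma}.

\subsection{Further connections and related results}

For Furstenberg problems over other fields, see Shen \cite{Sh} in the $p$-adic case, and Miao and Xie \cite{MX} in the finite field case. Real hyperplanes are treated in \cite{CS,Ni}. Complex lines are special $2$-planes in $\R^{4}$, and families of $k$-planes are studied in \cite{OSspread,CSWZ} under non-concentration hypotheses on the directions. We assume only lower bounds on dimension.

Elekes' observation \cite{El} turns Theorem \ref{thm:main} into a sum-product estimate. If $A \subset \CC$ has dimension $s > 0$, the lines $y = a(x-a')$ with $a,a' \in A$ show that $(A+A) \times (A \cdot A)$ is a complex $(s,2s)$-Furstenberg set. Its dimension is therefore at least $5s/2$ for $s \in (0,\tfrac{2}{3}] \cup (1,\tfrac{4}{3}]$.

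\section{Preliminaries}\label{s:prelim}

\subsection{Notation and tools from additive combinatorics}

In Sections \ref{s:prelim}--\ref{s:furst}, the scale $\delta \in 2^{-\N}$ runs through a sequence tending to $0$. Sets and random variables depend on $\delta$, and we pass to subsequences freely. Scales of the form $\delta^{r}$ are rounded to powers of $2$. We write $A \lesssim B$ for $A = O(B)$, and $A \lessapprox B$ for $A \leq \delta^{-o(1)}B$. We write $A \approx B$ if $A \lessapprox B \lessapprox A$.

Given $N = N(\delta)$ and sets $E,F \subset \CC$ with $|E|_{\delta} \approx |F|_{\delta} \approx N$, write $E \sim F$ if $|E-F|_{\delta} \lessapprox N$. The following are Ruzsa's triangle inequality, the Pl\"unnecke--Ruzsa inequalities, and the Balog--Szemer\'edi--Gowers theorem \cite[Chapters 2 and 6]{TV}, applied after rounding to $\delta\Z[\mathrm{i}]$.
\begin{itemize}
\item[(R1)] The relation $\sim$ is symmetric and transitive. It is preserved by passing to subsets of covering number $\approx N$, and by multiplying both sets by $\lambda$ with $|\lambda| \approx 1$.
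\item[(R2)] If $E \sim F_{j}$ for $1 \leq j \leq m$, with $m$ fixed, then $|\pm F_{1} \pm \dots \pm F_{m}|_{\delta} \lessapprox N$.
\item[(R3)] Let $E,F$ be $\delta$-separated sets of cardinality $\approx N$, and let $|\lambda| \approx 1$. Suppose that $\approx N^{2}$ pairs $(e,f) \in E \times F$ have $e+\lambda f$ in a set of covering number $\lessapprox N$. Then $-E' \sim \lambda F'$ for some $E' \subset E$ and $F' \subset F$ of cardinality $\approx N$.
\end{itemize}
The losses in the conclusions are polynomial in those in the hypotheses, so the statements hold uniformly over families of sets.

\subsection{Uniform families of random variables}

We use a form of entropy that does the pigeonholing once and for all. It is modelled on the effective dimension used by Lutz and Stull \cite{LS}, and on Hrushovski's coarse dimension \cite{Hr}.

A \emph{variable} is a random variable taking $\delta^{-O(1)}$ values. A finite tuple of variables is again a variable. The \emph{information} $\iota(X)$ is the random quantity equal to $\log_{\delta}\PP(X = x)$ on the event $\{X = x\}$. We put $\iota(X \mid W) := \iota(X,W)-\iota(W) \geq 0$. Suppose that on an event $\Omega$, each value of $W$ allows at most $\delta^{-c}$ values of $X$. Summing conditional probabilities gives
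\begin{equation}\label{eq:count}
\PP\big(\Omega \cap \{\iota(X \mid W) > c+\e\}\big) \leq \delta^{\e}, \qquad \e > 0.
\end{equation}

\begin{definition}[Uniform family]
A family of variables is \emph{uniform} if, for every finite tuple $X$ from the family, $\iota(X)$ converges in probability to a constant. The constant is denoted $\dd(X)$ and called the \emph{dimension} of $X$.
\end{definition}

\begin{lemma}\label{l:uniform}
Any countable family of variables becomes uniform after passing to a subsequence and conditioning on events of probability $\delta^{o(1)}$. For every tuple, the difference between the old and the new information tends to $0$ in the new probability. If the old information converged in probability to a constant, then this constant is the new dimension.
\end{lemma}

\begin{proof}
Enumerate the tuples and fix $m$. For small $\delta$, the following holds with probability at least $\tfrac{1}{2}$: the informations of the first $m$ tuples are bounded by a constant (by \eqref{eq:count}), and those which converge are within $1/m$ of their limits. Pigeonholing gives a sub-event $\Omega$ with $\PP(\Omega) \gtrsim_{m} 1$ on which each of these informations varies by at most $1/m$.

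Let $m \to \infty$ so slowly that $\PP(\Omega) = \delta^{o(1)}$, and pass to a subsequence along which the values on $\Omega$ converge. Put $\PP' := \PP(\cdot \mid \Omega)$. For any $X$ we have $\PP'(X = x) \leq \PP(X = x)/\PP(\Omega)$. On the other hand, the values $x$ with $\PP'(X = x) < \delta^{\e}\PP(X = x)$ have total $\PP'$-probability at most $\delta^{\e}$. All the claims follow.
\end{proof}

We apply Lemma \ref{l:uniform} without comment whenever new variables are introduced. This does not change the dimensions already defined. Put
\[ \dd(X \mid W) := \dd(X,W)-\dd(W), \qquad \II(X:Y \mid W) := \dd(X \mid W)-\dd(X \mid Y,W), \]
and omit $W$ when it is constant. By \eqref{eq:count} the informations are uniformly integrable, so $\dd(X)$ is the limit of the Shannon entropies $H(X)/\log(1/\delta)$. All the usual entropy inequalities therefore hold for $\dd$ and $\II$.

Variables are called \emph{independent} if their joint dimension is the sum of their dimensions, and \emph{independent over $W$} if the same holds for $\dd(\cdot \mid W)$. The word is used in this weak sense unless stated otherwise. We say that $W$ \emph{determines} $X$ if each value of $W$ allows $\lessapprox 1$ values of $X$. In that case $\dd(X \mid W) = 0$. Two variables are \emph{equivalent} if each determines the other.

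A \emph{number} is a variable $x$ with values in $\delta\Z[\mathrm{i}]$ and $|x| \lessapprox 1$. The results of arithmetic operations are rounded to this grid, and identities between numbers are meant up to errors $\lessapprox \delta$. For $r \in [0,1]$, let $x_{r}$ be the lower left corner of the dyadic $\delta^{r}$-square containing $x$. We use the same notation for pairs of numbers. With each number, we include its roundings $x_{r}$ for rational $r$ in the family. By \eqref{eq:count}, dimensions involving $x_{r}$ are then defined for all real $r \in [0,1]$, and they are $2$-Lipschitz in $r$.

We will use three further operations.

\smallskip
\noindent\emph{Freezing.} We may condition on a typical value of a variable $W$. By Markov's inequality and a diagonal argument, the value can be chosen so that the family stays uniform, with $\dd$ replaced by $\dd(\cdot \mid W)$.

\smallskip
\noindent\emph{Copying.} A \emph{copy of $X$ over $W$} is a variable $X'$ sampled afresh from the conditional law of $X$ given $W$. The pair $(X',W)$ satisfies the same identities, and has the same dimensions, as $(X,W)$. Also $\II(X':Y \mid W) = 0$ for every earlier variable $Y$, because $\iota(X' \mid W,Y) = \iota(X' \mid W)$ before Lemma \ref{l:uniform} is applied.

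\smallskip
\noindent\emph{Limits.} Suppose that for each $k \in \N$ we have a uniform family of numbers, with the same index set and with its own sequence of scales. Choose one scale from the $k$th sequence. Take it so small that the relevant $o(1)$ exponents are at most $1/k$, and the first $k$ informations are within $1/k$ of their limits with probability at least $1-1/k$. Along a subsequence we obtain a uniform family whose dimensions are the limits of the given ones.

\begin{definition}[Frostman and branching conditions]
A number, or a pair of numbers, $x$ is \emph{$s$-Frostman over $W$} if $\dd(x_{r} \mid W) \geq sr$ for $r \in [0,1]$. If $W$ is constant, we say that $x$ is \emph{$s$-Frostman}. It is \emph{$s$-branching} if $\dd(x_{r'} \mid x_{r}) \geq s(r'-r)$ for $0 \leq r \leq r' \leq 1$.
\end{definition}

\begin{remark}\label{rem:divide}
Let $x$ be $s$-Frostman over a number $w$, where $s > 0$. For fixed $r > 0$, the event $\{|x-w| \leq \delta^{r}\}$ allows $O(1)$ values of $x_{r}$ for each value of $w$. By \eqref{eq:count} its probability tends to $0$. After discarding an event of probability $o(1)$, we may thus assume that $|x-w| \approx 1$, and divide by $x-w$.
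\end{remark}

\subsection{Flags and their blow-ups}

\begin{definition}[Flag]
A \emph{flag} $(p,\ell)$ consists of two pairs of numbers $p = (x,y)$ and $\ell = (\theta,z)$ with $y = \theta x+z$. Its \emph{gain} is $\II(p:\ell)$. Its \emph{profiles} are the non-decreasing $2$-Lipschitz functions
\[ f(a) := \dd(x_{a} \mid \ell), \qquad g(b) := \dd(\theta_{b} \mid p), \qquad a,b \in [0,1]. \]
It is a \emph{$(\sigma,s)$-flag} if $f(a) \geq \sigma a$ and $g(b) \geq sb$ for all $a,b$. It is a \emph{product flag of type $(\alpha,\beta)$} if $x$ is $\alpha$-branching and independent of $\ell$, and $\theta$ is $\beta$-branching and independent of $p$.
\end{definition}

A flag is a random point together with a line through it. The gain $\dd(\ell)-\dd(\ell \mid p)$ compares the number of all lines with the number of lines through one point, as in Theorem \ref{thm:discrete}.

Let $a,b \geq 0$ and $c := a+b \leq 1$. Put $v := y-\theta_{b}x$, and define the \emph{cell}
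\[ w(a,b) := (x_{a},\theta_{b},v_{c}). \]
The local coordinates in the cell are
\[ X := \frac{x-x_{a}}{\delta^{a}}, \quad Y := \frac{v-v_{c}}{\delta^{a}\delta^{b}}, \quad \Theta := \frac{\theta-\theta_{b}}{\delta^{b}}, \quad Z := \frac{z+(\theta-\theta_{b})x_{a}-v_{c}}{\delta^{a}\delta^{b}}. \]
They satisfy $Y = \Theta X+Z$ up to an error $\lessapprox \delta^{1-c}$, and all four have modulus $\lessapprox 1$.

For $0 < \e \leq 1-c$, let $P$ and $L$ be the roundings of $(X,Y)$ and $(\Theta,Z)$ to scale $\delta^{\e}$. Freeze $w(a,b)$, and take $\delta^{\e}$ as the new scale. Then $(P,L)$ is a flag, the \emph{blow-up at $(a,b)$ of length $\e$}. Its dimension function is $\dd' = \e^{-1}\dd(\cdot \mid w(a,b))$.

\begin{lemma}\label{l:cells}
Write $w = w(a,b)$.
\begin{itemize}
\item[(i)] Each of $(p,\theta_{b})$ and $(\ell,x_{a})$ determines $w$. The cell $w(a,0)$ is equivalent to $p_{a}$.
\item[(ii)] The cell $w(a+\e,b)$ is equivalent to $(w,P)$, and $w(a,b+\e)$ is equivalent to $(w,L)$.
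\item[(iii)] Both $(w(a+\e,b),\theta_{b+\e})$ and $(w(a,b+\e),x_{a+\e})$ are equivalent to $(w,P,L)$.
\item[(iv)] In the blow-up, for $0 \leq r \leq r' \leq 1$,
\begin{align*}
\dd'(X_{r'} \mid X_{r},L) &\geq \e^{-1}\big(f(a+\e r')-f(a+\e r)\big), \\
\dd'(\Theta_{r'} \mid \Theta_{r},P) &\geq \e^{-1}\big(g(b+\e r')-g(b+\e r)\big).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
The numbers $v$ and $z+\theta x_{a}-\theta_{b}x_{a}$ differ by $\lessapprox \delta^{c}$. So $w$ has the two equivalent descriptions
\[ \big(x_{a},\theta_{b},(y-\theta_{b}x)_{c}\big) \qquad \text{and} \qquad \big(x_{a},\theta_{b},(z+\theta x_{a})_{c}\big). \]
Parts (i) and (ii) can be read off from these. Part (iii) follows from (ii) and $Y = \Theta X+Z$.

By (ii), the first left-hand side in (iv) equals $\e^{-1}\dd(x_{a+\e r'} \mid x_{a+\e r},w(a,b+\e))$. By (i), the conditioning variables are determined by $(x_{a+\e r},\ell)$, which gives the bound. The second bound is symmetric.
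\end{proof}

\subsection{Lemmas on Schnirelmann density}

Let $\Gamma$ be a finite abelian group. The \emph{level} of an element of $\{0,1,\ldots\} \times \Gamma$ is its first coordinate. For a set $A$ of such elements, let $A_{i} \subset \Gamma$ be its fibre at level $i$, and put $A(m) := |A_{1}|+\dots+|A_{m}|$. For trivial $\Gamma$ the next lemma is Mann's theorem \cite{Ma}, and the proof is Dyson's \cite{Dy}.

\begin{lemma}\label{l:mann}
Let $u > 0$ and $A,B \subset \{0,\ldots,n\} \times \Gamma$. Assume that $(0,0) \in B$, that $|A_{0}| \geq u$, and that $A(m)+B(m) \geq um$ for all $m \leq n$. Then $(A+B)(n) \geq un$.
\end{lemma}

\begin{proof}
We use induction on $n$ and, for fixed $n$, on $|B|$. If $B(n) = 0$, the claim follows from $A+B \supset A$. Otherwise some $e \in A$ satisfies $e+B \not\subset A$, for instance an element of maximal level. Choose such an $e$ of minimal level $l$, and put
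\begin{equation}\label{eq:dyson}
A' := A \cup (e+B), \qquad B' := B \cap (A-e),
\end{equation}
discarding elements of level greater than $n$. Then $A'+B' \subset A+B$, $(0,0) \in B'$ and $|B'| < |B|$. It remains to check that $A'(m)+B'(m) \geq um$ for $m \leq n$.

Each $b \in B \setminus B'$ of level in $[1,m-l]$ gives an element $e+b \in A' \setminus A$ of level in $[1,m]$. So we are done unless $B$ has an element of positive level in $(m-l,m]$. Let $b$ be such an element of minimal level $j$. Then
\[ A'(m)+B'(m) \geq A(m)+B(j-1) \geq u(j-1)+A(m)-A(j-1). \]
Put $r := m-j < l$. Every $a \in A$ of level at most $r$ satisfies $a+B \subset A$. This has two consequences. First, $A(r) \geq (A+B)(r) \geq ur$, by the induction on $n$. Second, translation by $b$ maps the levels $0,\ldots,r$ of $A$ into the levels $j,\ldots,m$ of $A$. Hence
\[ A(m)-A(j-1) \geq |A_{0}|+A(r) \geq u(m-j+1). \qedhere \]
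\end{proof}

\begin{lemma}\label{l:density}
Let $\sigma,s > 0$. Let $\alpha,\beta \colon [0,1] \to [0,2]$ be measurable, with $\int_{0}^{x}\alpha \geq \sigma x$ and $\int_{0}^{x}\beta \geq sx$ for all $x \in [0,1]$. Let $G \geq 0$ be measurable, and assume that
\[ G(a+b) \geq \Phi(\alpha(a),\beta(b)) \]
for almost every $(a,b)$ with $a+b \leq 1$. Then $\int_{0}^{1}G \geq \Phi(\sigma,s)$.
\end{lemma}

\begin{proof}
Fix a small $\eta > 0$ and an integer $M \geq 1/\eta$. Round $\alpha$ and $\beta$ down to multiples of $1/M$. The hypothesis on $G$ survives, since $\Phi$ is non-decreasing.

Let $J_{i} := ((i-1)/N,i/N]$. By the Lebesgue density theorem, if $N$ is large, then for all but $\eta N$ indices $i$ the function $\alpha$ takes a single value $a_{i}/M$ on at least a $(1-\eta)$-proportion of $J_{i}$. Put $a_{i} := 0$ for the other indices, and define $b_{j}$ from $\beta$ in the same way.

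Let $c \leq 1$ be a point of $J_{i}+J_{j} = J_{i+j-1} \cup J_{i+j}$ at distance more than $2\eta/N$ from the endpoints. Then $J_{i} \cap (c-J_{j})$ has length more than $2\eta/N$. It therefore contains a positive measure set of $a$ with $\alpha(a) \geq a_{i}/M$ and $\beta(c-a) \geq b_{j}/M$. By Fubini's theorem,
\begin{equation}\label{eq:cell}
\int_{J_{k}}G \geq \frac{1-2\eta}{N}\max_{i+j \in \{k,k+1\}}\Phi\Big(\frac{a_{i}}{M},\frac{b_{j}}{M}\Big), \qquad 1 \leq k \leq N.
\end{equation}

We have $(a_{1}+\dots+a_{m})/M \geq \sigma m-5\eta N$. Put $\sigma' := \sigma-\sqrt{\eta}$, and let $i_{0}$ maximise $\sigma' m-(a_{1}+\dots+a_{m})/M$ over $0 \leq m \leq N$. The maximum is non-negative, so $i_{0} \leq 5\sqrt{\eta}N$. By maximality,
\[ a_{i_{0}+1}+\dots+a_{i_{0}+m} \geq M\sigma' m, \qquad m \leq N-i_{0}. \]
Define $s'$ and $j_{0}$ similarly, and let $n := N-i_{0}-j_{0}$.

Order the group $\Gamma := (\Z/M\Z) \times (\Z/2\Z)$ as
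\[ (0,0),\ldots,(M-1,0),(0,1),\ldots,(M-1,1), \]
and let $S_{a}$ consist of the first $a$ elements. For $a,b \geq 1$, the set $S_{a}+S_{b}$ is again an initial segment. Its length is $\min\{a+b-1,M\}$ if $a,b \leq M$, and $\min\{a+b-1,2M\}$ otherwise. Thus
\begin{equation}\label{eq:segments}
M\Phi(a/M,b/M)-1 \leq |S_{a}+S_{b}| \leq M\Phi(a/M,b/M).
\end{equation}
Moreover, if $a \geq b$ and $h$ is the last element of $S_{a}$, then $S_{a}+S_{b} = S_{a} \cup (h+S_{b})$.

Define $A,B \subset \{0,\ldots,n\} \times \Gamma$ by $A_{i} := S_{a_{i_{0}+i}}$ and $B_{j} := S_{b_{j_{0}+j}}$ for $i,j \geq 1$, and by $A_{0} := A_{1}$ and $B_{0} := B_{1}$. Each fibre of $A+B$ is a union of nested sets, so \eqref{eq:cell} and \eqref{eq:segments} give
\[ \int_{0}^{1}G \geq \frac{1-2\eta}{MN}\,(A+B)(n). \]

By symmetry, assume $|A_{0}| \geq |B_{0}|$. Apply the transform \eqref{eq:dyson} once, with $e = (0,h)$, where $h$ is the last element of $A_{0}$. This preserves each sum $|A_{i}|+|B_{i}|$ and does not enlarge $A+B$. The new fibre $A_{0}'$ is $A_{0}+B_{0}$, which has at least $u := M\Phi(\sigma',s')-1$ elements. Lemma \ref{l:mann} now gives $(A+B)(n) \geq un$. Finally let $\eta \to 0$, and note that $\Phi(\sigma',s') \to \Phi(\sigma,s)$.
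\end{proof}

\section{Reduction to product flags}\label{s:reduction}

\subsection{Finding a good initial scale}

We first exchange a Frostman condition on the points for one on the points of a typical line.

\begin{lemma}\label{l:initial}
Let $(p,\ell)$ be a flag in which $p$ is $t$-Frostman and $\theta$ is $s$-Frostman over $p$. Let $0 < u < t$. Then either $\II(p:\ell) \geq u$, or there is a $(t-u,s)$-flag with gain at most $\II(p:\ell)$.
\end{lemma}

\begin{proof}
Let $a \in [0,1]$ maximise $(t-u)a-f(a)$. Then $f(a) \leq (t-u)a$, so
\[ \II(p_{a}:\ell) = \dd(p_{a})-f(a) \geq ua. \]
If $a = 1$, we are done. Otherwise let $(P,L)$ be the blow-up at $(a,0)$ of length $1-a$, and let $\gamma$ be its gain. It is a $(t-u,s)$-flag, by the choice of $a$ and Lemma \ref{l:cells}(iv). Given $p_{a}$, the variable $P$ is determined by $p$, and $L$ by $\ell$. Hence
\[ \II(p:\ell) = \II(p_{a}:\ell)+\II(p:\ell \mid p_{a}) \geq ua+(1-a)\gamma \geq \min\{u,\gamma\}. \qedhere \]
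\end{proof}

\subsection{Adding the gains of the blow-ups}

Fix a flag $(p,\ell)$ and $N \in \N$. For integers $i,j \geq 0$ with $i+j \leq N$, write $w_{i,j} := w(i/N,j/N)$ and $h_{i,j} := \dd(w_{i,j})$. Put
\[ \alpha_{i,j} := \dd(x_{(i+1)/N} \mid w_{i,j}) \quad (i < N), \qquad \beta_{i,j} := \dd(\theta_{(j+1)/N} \mid w_{i,j}) \quad (j < N). \]
These quantities lie in $[0,2/N]$. By Lemma \ref{l:cells}(ii), $\alpha_{i,j}$ is non-increasing in $j$, and $\beta_{i,j}$ is non-increasing in $i$.

For $i+j < N$, let $\gamma_{i,j}$ be the gain of the blow-up at $(i/N,j/N)$ of length $1/N$. By Lemma \ref{l:cells}(ii)--(iii), this blow-up satisfies
\begin{gather}
\gamma_{i,j} = \dd'(P)-\dd'(P \mid L) = N(h_{i+1,j}-h_{i,j}-\alpha_{i,j+1}), \label{eq:gain} \\
\II'(X:L) = N(\alpha_{i,j}-\alpha_{i,j+1}), \qquad \II'(\Theta:P) = N(\beta_{i,j}-\beta_{i+1,j}). \label{eq:drop}
\end{gather}

\begin{lemma}\label{l:telescope}
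We have $\displaystyle \frac{1}{N}\sum_{k=0}^{N-1}\max_{i+j=k}\gamma_{i,j} \leq \II(p:\ell)$.
\end{lemma}

\begin{proof}
For $i+j = k \leq N$, define
\[ J(i,j) := h_{i,j}-\sum_{m<i}\alpha_{m,k-m}-\sum_{m<j}\beta_{k-m,m}. \]
Lemma \ref{l:cells}(iii) gives $h_{i+1,j}+\beta_{i+1,j} = h_{i,j+1}+\alpha_{i,j+1}$ for $i+j < N$. This says exactly that $J(i+1,j) = J(i,j+1)$. So $J(i,j)$ depends only on $k = i+j$, and we denote it by $J_{k}$.

For any $i,j$ with $i+j = k < N$, the monotonicity properties above and \eqref{eq:gain} give
\[ J_{k+1}-J_{k} = J(i+1,j)-J(i,j) \geq h_{i+1,j}-h_{i,j}-\alpha_{i,j+1} = \gamma_{i,j}/N. \]
Clearly $J_{0} = 0$. By Lemma \ref{l:cells}(i), we have $\alpha_{m,N-m} \geq f((m+1)/N)-f(m/N)$. Therefore
\[ J_{N} = J(N,0) \leq \dd(p)-f(1) = \dd(p)-\dd(p \mid \ell) = \II(p:\ell). \qedhere \]
\end{proof}

\subsection{Almost all blow-ups are products}

\begin{proposition}\label{prop:tangent}
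Let $(p,\ell)$ be a flag with profiles $f$ and $g$. There is a measurable function $G \geq 0$ on $[0,1]$ with $\int_{0}^{1}G \leq \II(p:\ell)$ and the following property. For almost every $(a,b)$ with $a,b > 0$ and $a+b < 1$, there is a product flag of type $(f'(a),g'(b))$ with gain at most $G(a+b)$.
\end{proposition}

\begin{proof}
Let $N$ run through the powers of $2$. Put $G_{N}(c) := \max\{\gamma_{i,j} : i+j = \lfloor cN \rfloor\}$ for $c \in [0,1)$, and $G := \liminf G_{N}$. Lemma \ref{l:telescope} and Fatou's lemma give the bound on $\int G$.

For $0 < a < c < 1$, consider the blow-up with indices $i := \lfloor aN \rfloor$ and $j := \lfloor cN \rfloor-i$. Let $D_{N}(a,c)$ be the sum of the two quantities in \eqref{eq:drop}. The first telescopes in $j$ and the second in $i$, so
\[ \iint D_{N}(a,c) \, da \, dc \leq N^{-2} \cdot 4N. \]
This is summable over powers of $2$. Hence $D_{N}(a,c) \to 0$ for almost every $(a,c)$.

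Fix such a pair for which, in addition, $f$ is differentiable at $a$ and $g$ is differentiable at $b := c-a$. Take a limit of the blow-ups along a sequence of $N$ with $G_{N}(c) \to G(c)$. The limit is a flag with gain at most $G(c)$. In it, $X$ is independent of $L$, and $\Theta$ is independent of $P$.

Since $|i/N-a| \leq 1/N$ and $|j/N-b| \leq 1/N$, the right-hand sides in Lemma \ref{l:cells}(iv) converge to $f'(a)(r'-r)$ and $g'(b)(r'-r)$. So $X$ is $f'(a)$-branching and $\Theta$ is $g'(b)$-branching.
\end{proof}

\section{The complex $ABC$ problem}\label{s:ABC}

The goal of this section is the following form of the $ABC$ theorem.

\begin{thm}\label{thm:ABC}
Let $\alpha,\beta > 0$. Every product flag of type $(\alpha,\beta)$ has gain at least $\Phi(\alpha,\beta)$.
\end{thm}

\subsection{The additive structure of a product flag}

The next lemma corresponds to the step in \cite[Section 3]{OS} where the roles of $B$ and $C$ are exchanged.

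\begin{lemma}\label{l:additive}
Suppose that a product flag of type $(\alpha,\beta)$ has gain $\gamma$. Then there are numbers $x,x',\theta,\theta',U$ such that:
\begin{itemize}
\item[(i)] $x,x'$ are $\alpha$-branching, and $\theta,\theta'$ are $\beta$-branching;
\item[(ii)] the four variables $(\theta',U)$, $\theta$, $x$, $x'$ are independent;
\item[(iii)] $\dd(U \mid \theta') = \dd\big(U+(\theta'-\theta)(x-x') \mid \theta'\big) = \gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(p,\ell)$ be the flag. Since $\dd(\ell \mid p) = \dd(\theta \mid p) = \dd(\theta)$, we have $\gamma = \dd(z \mid \theta)$. Let $(\theta',U)$ be a copy of $(\theta,z)$ over $p$. Then $\dd(U \mid \theta') = \gamma$ and
\[ z = U+(\theta'-\theta)x. \]
Here $x$ is independent of $(\theta',U)$, and $\theta$ is independent of $(p,\theta',U)$. So $(\theta',U)$, $\theta$, $x$ are independent. For the same reason $(\theta,z)$, $\theta'$, $x$ are independent.

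Let $(U',x')$ be a copy of $(U,x)$ over $(\theta',\theta,z)$. Then
\[ \dd(x' \mid \theta',\theta,z,U,x) = \dd(x \mid \theta',\theta,z) = \dd(x) = \dd(x'), \]
which proves (ii). We also have $z = U'+(\theta'-\theta)x'$, and hence $U' = U+(\theta'-\theta)(x-x')$. Now (iii) follows from $\dd(U' \mid \theta') = \dd(U \mid \theta')$.
\end{proof}

\subsection{A weak $ABC$ theorem}

The following is a Bourgain-type sum-product theorem. Related complex results appear in \cite{BG,OR}. We need a version with no hypothesis about concentration near real lines, so we give a proof. Step 1 is standard, see \cite{Bo2}. Step 2 adapts the dichotomy between gaps and density of Guth, Katz and Zahl \cite{GKZ}.

\begin{proposition}\label{prop:weak}
Let $\alpha,\beta > 0$. The gain $\gamma$ of a product flag of type $(\alpha,\beta)$ satisfies $\gamma \geq \beta$. If $\beta \notin \{1,2\}$, then $\gamma > \beta$.
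\end{proposition}

\begin{proof}
Apply Lemma \ref{l:additive}, put $T := \theta'-\theta$ and $V := x-x'$, and freeze $\theta'$. Then $U,T,V$ are independent, $T$ is $\beta$-branching, and $V$ is $\alpha$-Frostman. We may assume $|V| \approx 1$ by Remark \ref{rem:divide}. We obtain
\[ \gamma = \dd(U) = \dd(U+TV) \geq \dd(U+TV \mid U,V) = \dd(T) \geq \beta. \]
Assume from now on that $\gamma = \beta \in (0,1) \cup (1,2)$. Then $\dd(T) = \beta$, and the branching condition forces $\dd(T_{r}) = \beta r$ for all $r$.

\smallskip
\emph{Step 1: a set with many multipliers.} Consider the informations of $U$, $T$, $V$, $(U,T,V)$ and $U+TV$, and those of $T_{r},V_{r}$ for $r$ in a grid whose mesh tends to $0$ slowly. On an event of probability $1-o(1)$, all of them are within $o(1)$ of their limits. Let $\mathsf{U},\mathsf{T},\mathsf{V}$ be the sets of values of $U,T,V$ on this event. Then $|\mathsf{U}| \approx |\mathsf{T}| \approx \delta^{-\beta}$, and
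\begin{equation}\label{eq:regular}
|\mathsf{T} \cap B(q,R)|_{\rho} \lessapprox (R/\rho)^{\beta}, \qquad |\mathsf{V} \cap B(q,\rho)| \lessapprox \rho^{\alpha}|\mathsf{V}|
\end{equation}
for $q \in \CC$ and $\delta \leq \rho \leq R \leq 1$. By independence, $\approx |\mathsf{U}||\mathsf{T}||\mathsf{V}|$ triples occur on the event. The corresponding values of $U+TV$ form a set of cardinality $\lessapprox \delta^{-\beta}$.

We use (R1)--(R3) with $N = \delta^{-\beta}$. For $\approx |\mathsf{V}|$ values $v \in \mathsf{V}$, (R3) gives subsets $\mathsf{U}_{v} \subset \mathsf{U}$ and $\mathsf{T}_{v} \subset \mathsf{T}$ with $-\mathsf{U}_{v} \sim v\mathsf{T}_{v}$. By Cauchy--Schwarz, there is a $v_{0}$ such that
\[ |(\mathsf{U}_{v} \times \mathsf{T}_{v}) \cap (\mathsf{U}_{v_{0}} \times \mathsf{T}_{v_{0}})| \approx \delta^{-2\beta} \]
for $\approx |\mathsf{V}|$ of these values. Put $H := \mathsf{T}_{v_{0}}$. Then $H \sim H$ by (R1), and for such $v$,
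\[ vH \sim v(H \cap \mathsf{T}_{v}) \sim -(\mathsf{U}_{v} \cap \mathsf{U}_{v_{0}}) \sim v_{0}H. \]
Let $\Lambda$ be the set of the ratios $v/v_{0}$. We have $H \sim \lambda H$ for $\lambda \in \Lambda$, and $|\Lambda|_{\rho} \gtrapprox \rho^{-\alpha}$ for $\rho \in [\delta,1]$.

Let $R_{k}$ be the set of sums of at most $k$ terms of the form $\pm\lambda_{1}\cdots\lambda_{j}$, with $0 \leq j \leq k$ and $\lambda_{i} \in \Lambda$. Fix $k$, and let $E$ be either $H+H-H-H$, or $aH+bH$ with $a,b \in R_{k}$. Then $|E+H|_{\delta} \lessapprox \delta^{-\beta}$ by (R1) and (R2). By \eqref{eq:regular}, some $\rho$-square contains $\gtrapprox (\rho/\delta)^{\beta}$ points of $H$, so $|E+H|_{\delta} \gtrapprox |E|_{\rho}(\rho/\delta)^{\beta}$. We conclude that
\begin{equation}\label{eq:small}
|H+H-H-H|_{\rho} \lessapprox \rho^{-\beta}, \qquad |aH+bH|_{\rho} \lessapprox \rho^{-\beta},
\end{equation}
uniformly for $\rho \in [\delta,1]$ and $a,b \in R_{k}$.

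\smallskip
\emph{Step 2: ratios of multipliers are dense in $[0,1]$.} Along a subsequence, we have $|R_{k}|_{\delta^{r}} \approx \delta^{-\varphi_{k}(r)}$ for each $k$, uniformly in $r \in [0,1]$. The functions $\varphi_{k}$ are $2$-Lipschitz and increase with $k$, so they converge uniformly to a function $\varphi$. Put
\[ \kappa := \inf_{0 < r \leq 1}\varphi(r)/r \geq \alpha. \]
Fix a small $\eta \in (0,\tfrac{1}{4})$, depending only on $\beta$. Choose $r \in (0,1]$, and then $k$, such that with $c := \eta r$,
\begin{equation}\label{eq:choice}
\varphi(r) \leq \kappa r+\alpha c/10 \qquad \text{and} \qquad \varphi_{k} \geq \varphi-\alpha c/10.
\end{equation}
Let $Q := \{a/b : a,b \in R_{k}-R_{k},\ |b| \geq \delta^{c}\}$. We claim that for small $\delta$,
\begin{equation}\label{eq:closed}
\dist\big(\tfrac{q+e}{2},Q\big) \leq \delta^{r-2c} \qquad \text{whenever } q \in Q,\ |q| \leq 2,\ e \in \{0,1\}.
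\end{equation}

Write $q = a/b$ as in the definition of $Q$, with $|b| \approx \delta^{c'}$ and $c' \in [0,c]$. Let $\Lambda_{1}$ be a maximal $(\delta^{r}/|b|)$-separated subset of $R_{k}$, and $\Lambda_{2}$ a maximal $\delta^{c}$-separated one. Consider the map
\[ \Lambda_{1} \times \Lambda_{2} \ni (\lambda,\mu) \mapsto 2b\lambda-(a+eb)\mu. \]
Its domain has $\approx \delta^{-\varphi_{k}(r-c')-\varphi_{k}(c)}$ elements. Its image $E$ lies in $R_{8k^{2}}$ and has diameter $\lessapprox \delta^{c'}$. Therefore
\[ |E|_{\delta^{r}} \lessapprox \frac{|E+R_{k}|_{\delta^{r}}}{|R_{k}|_{\delta^{c'}}} \lessapprox \delta^{-\varphi(r)+\varphi_{k}(c')}. \]
By \eqref{eq:choice} and the definition of $\kappa$,
\[ \varphi_{k}(r-c')+\varphi_{k}(c')+\varphi_{k}(c)-\varphi(r) \geq \kappa c-\tfrac{4}{10}\alpha c > 0. \]
So two distinct pairs $(\lambda,\mu)$ and $(\lambda',\mu')$ have images within $\delta^{r}$ of each other. The separation of $\Lambda_{1}$ rules out $\mu = \mu'$. Dividing by $2b(\mu-\mu')$, we find that $(\lambda-\lambda')/(\mu-\mu') \in Q$ is within $\delta^{r-2c}$ of $(q+e)/2$. This proves \eqref{eq:closed}.

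Since $0 \in Q$, induction on the number of binary digits shows that every dyadic rational in $[0,1)$ is within $2\delta^{r-2c}$ of $Q$. Put $\rho := \delta^{r/2}$. Then every $\xi \in [0,1]$ is within $\rho$ of some $a/b \in Q$, and \eqref{eq:small} gives
\begin{equation}\label{eq:real}
|H+\xi H|_{\rho} \lessapprox \delta^{-2c}|bH+aH|_{\rho} \lessapprox \rho^{-\beta-4\eta}, \qquad \xi \in [0,1].
\end{equation}

\smallskip
\emph{Step 3: the difference set contains large parts of segments.} Let $H'$ be a maximal $\rho$-separated subset of $H$. By \eqref{eq:regular}, $|H'| \approx \rho^{-\beta}$. Let $D$ be the closed $2\rho$-neighbourhood of $H-H$.

Fix $\xi \in [0,1]$. By \eqref{eq:real} and Cauchy--Schwarz, there are $\gtrapprox \rho^{4\eta}|H'|^{3}$ quadruples in $H'$ with $|h_{1}+\xi h-h_{2}-\xi h'| \leq 2\rho$. Each pair $(h,h')$ belongs to $\lesssim |H'|$ of them. Hence $\xi(h-h') \in D$ for $\gtrapprox \rho^{4\eta}|H'|^{2}$ pairs $(h,h')$.

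By Fubini's theorem, there are $h' \in H'$ and $F \subset H'-h'$ such that $|F| \gtrapprox \rho^{4\eta-\beta}$ and
\[ \mathcal{L}^{1}\{\xi \in [0,1] : \xi h \in D\} \gtrapprox \rho^{4\eta}, \qquad h \in F. \]

Suppose first that $\beta < 1$. By \eqref{eq:regular}, some $h \in F$ has $|h| \geq \rho^{5\eta/\beta}$. Then $|D|_{\rho} \gtrapprox \rho^{-1+4\eta+5\eta/\beta}$. This contradicts \eqref{eq:small} for small $\eta$.

Suppose next that $1 < \beta < 2$, and put $\omega := \rho^{5\eta/(\beta-1)}$. By \eqref{eq:regular}, the $\omega$-neighbourhood of a real line contains $\lessapprox \omega^{\beta-1}\rho^{-\beta} = \rho^{5\eta-\beta}$ points of $F$. So there are $h_{1},h_{2} \in F$ with $|h_{1}| \geq \omega$ and $\dist(h_{2},\R h_{1}) \geq \omega$. It follows that $D+D$ has area $\gtrapprox \omega^{2}\rho^{8\eta}$. By \eqref{eq:small} its area is $\lessapprox \rho^{2-\beta}$. For small $\eta$ this is again a contradiction.
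\end{proof}

\subsection{A strict Kaufman bound}

The next proposition plays the part that the $\e$-improvement of \cite{OS23} plays over the reals.

\begin{proposition}\label{prop:kaufman}
Let $0 < s \leq t$. Let $(p,\ell)$ be a flag in which $p$ is $t$-Frostman and $\theta$ is $s$-Frostman over $p$. Then $\II(p:\ell) \geq s$. If $s < t$ and $s \notin \{1,2\}$, then $\II(p:\ell) > s$.
\end{proposition}

\begin{proof}
We show that every $(\sigma,s)$-flag with $\sigma > 0$ has gain at least $s$, and more than $s$ if $s \notin \{1,2\}$. The proposition then follows from Lemma \ref{l:initial}, with $u \nearrow s$ for the first claim and $u \in (s,t)$ for the second.

Let such a flag have gain $\gamma$ and profiles $f,g$, and let $G$ be given by Proposition \ref{prop:tangent}. Since $f(a) \geq \sigma a$, the set $\{f' > 0\}$ has positive measure in every neighbourhood of $0$. By Proposition \ref{prop:weak}, there are positive numbers $a_{m} \to 0$ such that
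\begin{equation}\label{eq:shift}
G(a_{m}+b) \geq g'(b) \qquad \text{for almost every } b \in (0,1-a_{m}),
\end{equation}
with strict inequality where $g'(b) \notin \{0,1,2\}$. Translation is continuous in $L^{1}$, so $G \geq g'$ almost everywhere. Hence $\gamma \geq \int G \geq g(1) \geq s$.

Suppose that $\gamma = s$. Then $G = g'$ almost everywhere, and $g(1) = s$. By \eqref{eq:shift}, the increments of $g$ over consecutive intervals of length $a_{m}$ are non-decreasing. Letting $m \to \infty$, we see that $g$ is convex, so $g(b) \leq sb$. The reverse inequality holds by assumption. Thus $G = g' = s$ almost everywhere, and \eqref{eq:shift} is an equality. This forces $s \in \{1,2\}$.
\end{proof}

\subsection{Radial projections of products}

We now run the bootstrap of \cite{OSW}, in the form of an extremal argument.

\begin{proposition}\label{prop:radial}
Let $\alpha,\beta > 0$. Let $x,x',y,y'$ be independent numbers, with $x,x'$ both $\alpha$-Frostman and $y,y'$ both $\beta$-Frostman. Then $\theta := (y-y')/(x-x')$ is $\Phi(\alpha,\beta)$-Frostman.
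\end{proposition}

\begin{proof}
By Remark \ref{rem:divide}, we may assume that $|x-x'| \approx |y-y'| \approx 1$. Write $p := (x,y)$ and $q := (x',y')$. Let $s$ be the infimum of $\dd(\theta \mid q)$ over all quadruples as in the statement, on all sequences of scales. Since $\dd(\theta \mid q,x) = \dd(y)$ and $\dd(\theta \mid q,y) = \dd(x)$, we have
\begin{equation}\label{eq:start}
s \geq \max\{\alpha,\beta\}.
\end{equation}

Rounding an admissible quadruple to scale $\delta^{r}$ gives another admissible quadruple. Hence $\dd(\theta_{r} \mid q_{r}) \geq sr$. Also $\II(\theta_{r}:q \mid q_{r}) \leq \II(p_{r}:q \mid q_{r}) = 0$. So $\theta$ is always $s$-Frostman over $q$, and by symmetry also over $p$. It remains to prove that $s \geq \Phi(\alpha,\beta)$.

By taking a limit, we find a quadruple with $\dd(\theta \mid q) = s$. Let $\ell := (\theta,y-\theta x)$ be the line through $p$ and $q$. As $p$ and $q$ are independent,
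\[ \II(p:\ell) \leq \II(p:\ell,q) = \II(p:\ell \mid q) \leq \dd(\ell \mid q) = s. \]
The point $p$ is $(\alpha+\beta)$-Frostman. By Proposition \ref{prop:kaufman}, either $s \geq \alpha+\beta$ or $s \in \{1,2\}$. By \eqref{eq:start}, the case $s = 1$ requires $\max\{\alpha,\beta\} \leq 1$. In every case $s \geq \Phi(\alpha,\beta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ABC}}

Let $\gamma$ be the gain, and take the numbers given by Lemma \ref{l:additive}. Let $(\theta_{\ast},x_{\ast},x_{\ast}')$ be a copy of $(\theta,x,x')$ over $(\theta',U)$. The seven variables $(\theta',U),\theta,x,x',\theta_{\ast},x_{\ast},x_{\ast}'$ are then independent. Put
\[ D := (\theta'-\theta)(x-x'), \qquad D_{\ast} := (\theta'-\theta_{\ast})(x_{\ast}-x_{\ast}'), \qquad S := U+D+D_{\ast}. \]

We first bound the dimension of $S$ by the entropy form of Pl\"unnecke's inequality, due to Kaimanovich and Vershik \cite{KV}. The numbers $U,D,D_{\ast}$ are independent over $\theta'$, so
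\[ \II(D_{\ast}:S \mid \theta') \leq \II(D_{\ast}:U+D_{\ast},D \mid \theta') = \dd(U+D_{\ast} \mid \theta')-\dd(U \mid \theta') = 0. \]
Consequently
\begin{equation}\label{eq:plunnecke}
\dd(S \mid \theta') = \dd(S \mid \theta',D_{\ast}) \leq \dd(U+D \mid \theta') = \gamma.
\end{equation}

Next we view $S$ as a projection of the point $p := (x,\theta_{\ast})$. Put
\[ W := (\theta',U,\theta,x',x_{\ast},x_{\ast}'), \qquad \xi := \frac{\theta'-\theta}{x_{\ast}-x_{\ast}'}, \qquad \zeta := \theta_{\ast}-\xi x. \]
Then $S+(x_{\ast}-x_{\ast}')\zeta$ is determined by $W$, so $(S,W)$ and $(\zeta,W)$ are equivalent.

The point $p$ is $(\alpha+\beta)$-Frostman and independent of $W$. The slope $\xi$ is a function of $W$, and it is $\Phi(\alpha,\beta)$-Frostman by Proposition \ref{prop:radial}. It is therefore $\Phi(\alpha,\beta)$-Frostman over $p$. Applying the first part of Proposition \ref{prop:kaufman} to the flag $(p,(\xi,\zeta))$, and then \eqref{eq:plunnecke}, we get
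\[ \Phi(\alpha,\beta) \leq \II(p:\xi,\zeta) \leq \II(p:W,\zeta) = \II(p:\zeta \mid W) \leq \dd(\zeta \mid W) = \dd(S \mid W) \leq \gamma. \]
This proves Theorem \ref{thm:ABC}. \qed

\section{Furstenberg set estimates}\label{s:furst}

We can now remove the product structure from Theorem \ref{thm:ABC}.

\begin{thm}\label{thm:flags}
Let $\sigma,s > 0$. Every $(\sigma,s)$-flag has gain at least $\Phi(\sigma,s)$.
\end{thm}

\begin{proof}
Let $f,g$ be the profiles, and let $G$ be given by Proposition \ref{prop:tangent}. By Theorem \ref{thm:ABC}, $G(a+b) \geq \Phi(f'(a),g'(b))$ for almost every $(a,b)$. Apply Lemma \ref{l:density} to $f'$ and $g'$.
\end{proof}

\begin{cor}\label{cor:flags}
Let $s \in (0,2]$ and $t \in (0,4]$. Let $(p,\ell)$ be a flag in which $p$ is $t$-Frostman and $\theta$ is $s$-Frostman over $p$. Then $\II(p:\ell) \geq \uu(s,t)$.
\end{cor}

\begin{proof}
Let $0 < u < \uu(s,t)$. Then $u < t$, $u < 2$ and $u < (t-u)+s$. If $s \leq 1$, we also have $u < 1$ or $t-u > 1$. In all cases $\Phi(t-u,s) \geq u$. Lemma \ref{l:initial} and Theorem \ref{thm:flags} give $\II(p:\ell) \geq u$.
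\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
If the theorem fails, there are counterexamples along a sequence with $\delta \to 0$ and $\e \to 0$. Passing to a subsequence, assume that $\log_{1/\delta}M$ converges to some $m$; clearly we may take $M \geq 1$.

Choose $p = (x,y)$ uniformly from $P$, and then $\theta$ uniformly from $\Theta(p)$. Let $\ell := (\theta,y-\theta x)$. By the $\delta$-separation, rounding to the grid replaces $p$ and $\theta$ by equivalent variables, so we obtain a flag. For every outcome,
\[ \iota(p_{r}) \geq tr-o(1), \qquad \iota(\theta_{r} \mid p) \geq sr-o(1), \qquad \iota(\theta \mid p) \geq m-o(1). \]
By Lemma \ref{l:uniform}, these inequalities pass to dimensions. Thus Corollary \ref{cor:flags} applies, and $\dd(\ell \mid p) \geq m$. But $\ell$ takes $\lessapprox M\delta^{-u}$ values, so $\dd(\ell) \leq m+u$. This gives $\II(p:\ell) \leq u < \uu(s,t)$, a contradiction.
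\end{proof}

\section{From $\delta$-discretised to continuous results}\label{s:cont}

The deductions in this section follow the usual pattern, as in \cite[Section 6]{OS}. We use the discrete Frostman lemma \cite[Proposition A.1]{FO}, whose proof works in every dimension: a bounded set with $\mathcal{H}^{s}_{\infty}$-content at least $\lambda$ contains a $(\delta,s,O(1/\lambda))$-set of cardinality $\gtrsim \lambda\delta^{-s}$.

Write $\lambda(\delta) := \log^{-2}(1/\delta)$, which is summable over dyadic scales. Note also that $\uu(s',t') \to \uu(s,t)$ as $s' \nearrow s$ and $t' \nearrow t$.

\subsection{The lower bound in Theorem \ref{thm:main}}

Fix $0 < s'' < s' < s$, $0 < t' < t$ and $u < \uu(s',t')$. We use countable stability, and exchange the coordinates if necessary. This gives $c > 0$, a bounded set $F_{0} \subset F$, and a bounded set $\mathcal{L}$ of parameters $(\theta,z)$, such that
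\[ \mathcal{H}^{t'}_{\infty}(\mathcal{L}) \geq c \qquad \text{and} \qquad \mathcal{H}^{s'}_{\infty}\{x : (x,\theta x+z) \in F_{0}\} \geq c \quad \text{for } (\theta,z) \in \mathcal{L}. \]

Cover $F_{0}$ by sufficiently small dyadic cubes, and let $F_{\delta}$ be the union of those of side $\delta$. By subadditivity of content, applied twice, there are a scale $\delta$ and a set $\mathcal{L}' \subset \mathcal{L}$ such that
\[ \mathcal{H}^{t'}_{\infty}(\mathcal{L}') \geq \lambda(\delta) \qquad \text{and} \qquad \mathcal{H}^{s'}_{\infty}\{x : (x,\theta x+z) \in F_{0} \cap F_{\delta}\} \geq \lambda(\delta) \]
for all $(\theta,z) \in \mathcal{L}'$. Apply the discrete Frostman lemma to all these sets. Then apply Theorem \ref{thm:discrete}, with the pairs $(-\theta,z)$ as points and the numbers $x$ as slopes. The set in its conclusion consists of points $(x,z+\theta x) \in F_{\delta}$.

The cover therefore has $\gtrsim \lambda(\delta)\delta^{-s'-u}$ cubes of side $\delta$, which exceeds $\delta^{-s''-u}$ for small $\delta$. Hence $\Hd F \geq s''+u$, and the lower bound follows. \qed

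\subsection{The bounds in Theorem \ref{thm:proj} and Corollary \ref{cor:ABC}}

Fix $0 < s' < s$, $0 < t' < t$ and $0 < v < u < \uu(s',t')$. Suppose that $\Hd \pi_{\theta}(K) < v$ for all $\theta \in E$. We may assume that $E$ is bounded and $\mathcal{H}^{s'}_{\infty}(E) > 0$. By Frostman's lemma, a compact subset of $K$ carries a probability measure $\mu$ with $\mu(B(p,r)) \lesssim r^{t'}$.

Cover each $\pi_{\theta}(K)$ by sufficiently small dyadic squares, using at most $\delta^{-v}$ squares of each side $\delta$. Pigeonholing as above, we find an arbitrarily small scale $\delta$ and a $(\delta,s',O(1/\lambda))$-set $\Theta \subset E$, where $\lambda = \lambda(\delta)$, with the following property. For each $\theta \in \Theta$ there is a Borel set $K_{\theta} \subset \operatorname{spt}\mu$ such that
\[ \mu(K_{\theta}) \geq \lambda \qquad \text{and} \qquad |\pi_{\theta}(K_{\theta})|_{\delta} \leq \delta^{-v}. \]

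Let $\Theta(p) := \{\theta \in \Theta : p \in K_{\theta}\}$. The set of $p$ with $|\Theta(p)| \geq \lambda|\Theta|/2$ has $\mu$-measure at least $\lambda/2$. It therefore contains a $(\delta,t',O(1/\lambda))$-set $P$. For $p \in P$, the set $\Theta(p)$ is a $(\delta,s',O(\lambda^{-2}))$-set. Theorem \ref{thm:discrete} gives $|\Theta|\delta^{-v} \gtrsim \lambda|\Theta|\delta^{-u}$, which is false for small $\delta$. This proves the first claim of Theorem \ref{thm:proj}.

Now let $v$ be as in \eqref{eq:exc}. If $s \leq 2$ exceeds the right-hand side there, then $\uu(s,t) \geq v$. So for each $v' < v$, the set $\{\theta : \Hd \pi_{\theta}(K) \leq v'\}$ cannot have dimension $s$. A countable union over $v'$ gives \eqref{eq:exc}.

For Corollary \ref{cor:ABC}, let $\alpha,\beta,\gamma$ be the dimensions of $A,B,C$. Take $K := B \times A$ and $E := -C$, and note that $\Hd K \geq \alpha+\beta$. The hypothesis $\alpha < \Phi(\beta,\gamma)$ says that $\beta,\gamma > 0$, that $\alpha < \min\{\beta+\gamma,2\}$, and that $\alpha < 1$ if $\beta,\gamma \leq 1$. These conditions give $\uu(\gamma,\alpha+\beta) > \alpha$. \qed

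\subsection{Sharpness}

The first examples are Wolff's lattice examples \cite{Wo}, with $\Z$ replaced by $\Z[\mathrm{i}]$. Fix a rapidly increasing sequence of integers $n_{j}$. For $a \in [0,2]$ and $R \geq 1$, let
\[ E_{a}(R) := \{x \in [-R,R] : \dist(x,n_{j}^{-a/2}\Z) \leq R/n_{j} \text{ for all } j\}, \]
and put $G_{a}(R) := E_{a}(R)+\mathrm{i}E_{a}(R)$ and $G_{a} := G_{a}(1)$. The set $E_{a}(R)$ has dimension $a/2$ by \cite[Example 4.7]{Fa}, and it is covered by $O(n_{j}^{a/2})$ intervals of length $1/n_{j}$. Hence $\Hd G_{a}(R) = a$, and dimensions add in Cartesian products of these sets. Since $\Z[\mathrm{i}]$ is a ring, there is an absolute constant $R_{0}$ such that
\begin{equation}\label{eq:ring}
G_{a+b} \pm G_{a} \cdot G_{b} \subset G_{a+b}(R_{0}), \qquad a+b \leq 2.
\end{equation}

Below, $S$ and $T$ denote compact sets whose Hausdorff and box dimensions agree, with $\Hd S = s$. For every $(s,t)$, one of the following complex $(s,t)$-Furstenberg sets has dimension $s+\uu(s,t)$.
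\begin{itemize}
\item For $t \leq s$, take $S \times T$ with $\Hd T = t$, and the horizontal lines. The dimension is $s+t$.
\item For $s \leq t \leq 4-s$, put $b := (t-s)/2$. Take $G_{s} \times G_{s+b}(R_{0})$, and the lines with $(\theta,z) \in G_{b} \times G_{s+b}$. The dimension is $(3s+t)/2$.
\item For any $t$, take $S \times \CC$, and all non-vertical lines. The dimension is $s+2$.
\item For $s \leq 1$ and $t \leq 2$, take $S \times \R$ with $S \subset \R$, and the lines with $\theta,z \in \R$. The dimension is $s+1$.
\item For $s \leq 1$ and $2 < t \leq 3$, take $S \times (\R+\mathrm{i}T)$ with $S,T \subset \R$ and $\Hd T = t-2$, and the lines with $\theta \in \R$ and $z \in \R+\mathrm{i}T$. The dimension is $s+t-1$.
\end{itemize}

We turn to \eqref{eq:exc}. If $t/2 < v' < v$, then $K := G_{t-v'} \times G_{v'}$ has dimension $t$. By \eqref{eq:ring}, $\Hd \pi_{\theta}(K) \leq v'$ for all $\theta \in G_{2v'-t}$. Letting $v' \nearrow v$ shows that the term $2v-t$ is needed. If $v > \max\{1,t-1\}$, take $K \subset \R^{2}$ when $t \leq 2$, and $K := \R \times (\R+\mathrm{i}T)$ with $T$ as in the last example when $t > 2$. Then every real $\theta$ is exceptional, so the term $1$ is needed.

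Finally, let $\beta,\gamma > 0$. Depending on whether $\Phi(\beta,\gamma)$ equals $\beta+\gamma$, $1$ or $2$, take $(A,B,C) = (G_{\beta+\gamma},G_{\beta},G_{\gamma})$, or $B,C \subset A = \R$, or $A = \CC$. In each case $\Hd(A+cB) = \Hd A = \Phi(\beta,\gamma)$ for all $c \in C$. This completes the proofs of Theorems \ref{thm:main} and \ref{thm:proj}, and of Corollary \ref{cor:ABC}.

\end{document}
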